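\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\bb}{\mathfrak b}
\newcommand{\cR}{\mathcal R}
\newcommand{\cD}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\br}[1]{\left\langle #1\right\rangle}
\DeclareMathOperator{\supp}{supp}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title[Confinement for the Keller--Segel equation]{Confinement and convergence to equilibrium for the degenerate Keller--Segel equation in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the Keller--Segel equation in $\R^3$ with porous medium diffusion of exponent $m>3/2$. We prove that every solution with continuous, compactly supported initial data stays inside a fixed ball for all time. No symmetry or smallness is assumed.

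It follows that the solution converges uniformly to the steady state with the same mass and center of mass, and that its support converges as well. The proof adapts a barrier argument that Golding, Henderson, and Silvestre introduced for the velocity tails of the Landau and Boltzmann equations.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setting}
This paper studies the long time behavior of the Keller--Segel equation with degenerate diffusion,
\begin{equation}\label{eq:KS}
\partial_t\rho=\Delta\rho^m-\nabla\cdot(\rho\nabla v),
\qquad v=\frac1{4\pi|x|}*\rho,\qquad x\in\R^3.
\end{equation}
The equation models chemotaxis with crowding, and also an overdamped self-gravitating gas. When $m>4/3$, solutions are global and bounded. For each mass there is, up to translation, exactly one compactly supported steady state. The basic open question is whether this steady state attracts general solutions.

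Kim and Yao \cite{KY} answered the question for radial data. Carrillo, Hittmeir, Volzone, and Yao \cite{CHVY} proved that all steady states are radial, and they deduced convergence for general data in two dimensions. In three dimensions their argument lacks one ingredient, an estimate that prevents mass from escaping to infinity; see \cite{CHVY} and the survey \cite{CCY}. We prove such an estimate for all $m>3/2$. This range includes quadratic diffusion, $m=2$, and the monatomic gas, $m=5/3$.

\medskip
\noindent\textbf{The splitting scenario.}

\smallskip
The Newtonian potential is bounded at infinity in $\R^3$. The free energy therefore does not prevent a solution from breaking into clumps that drift apart, each of them nearly steady. At distance $R$ the attraction between clumps is of order $R^{-2}$, while the pressure inside a clump can be of order one. Any proof of confinement has to detect the first effect in the presence of the second.

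A similar difficulty arises in kinetic theory, where the nonlocal collision operator might feed the tail of the velocity distribution. Golding, Henderson, and Silvestre \cite{GHS} examine the operator only where the solution touches a steep power barrier. There the interaction with the bulk of the distribution has a favorable sign, and the remaining interactions are bounded by scaling. We apply this idea to the spatial tail of \eqref{eq:KS}.

\subsection{Main results}

\subsubsection{The mathematical setting}
We assume throughout that $m>3/2$, and that the initial datum $\rho_0\geq0$ is continuous and compactly supported, with mass $M>0$. After a translation, $\int x\rho_0\dd x=0$. We write $\rho$ for the global weak solution recalled in Section \ref{ss:known}, and set
\[
\cR(T)=\inf\{R>0:\ \supp\rho(t)\subset \overline B_R\text{ for all }t\in[0,T]\}.
\]
This radius is known to be finite for every finite $T$.

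\subsubsection{The a priori estimates}
The first estimate says that the tail cannot run ahead of the bulk.

\begin{theorem}\label{thm:tail}
There is $C$, depending only on $m$ and $\rho_0$, such that for every $T>0$,
\[
\cR(T)\le C\Big(1+\sup_{t\le T}\int|x|\rho(t,x)\dd x\Big).
\]
\end{theorem}

The second says that the bulk cannot spread over a large support.

\begin{theorem}\label{thm:bulk}
For every $\eps>0$ there is $C_\eps$, depending only on $\eps$, $m$, and $\rho_0$, such that for every $T>0$,
\[
\sup_{t\le T}\int|x|^2\rho(t,x)\dd x\le \eps\,\cR(T)^2+C_\eps .
\]
\end{theorem}

Together they bound $\cR(T)$ independently of $T$.

\medskip
\noindent\textbf{Idea of the proof.}

\smallskip
A barrier for $\rho$ itself is of little use, because a distant cloud can become dense under its own attraction. We put the barrier on
\begin{equation}\label{eq:U}
U(t,e,s)=\int(x\cdot e-s)_+\,\rho(t,x)\dd x,\qquad e\in\mathbb S^2,\quad s\in\R.
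\end{equation}
This function satisfies $\partial_tU=P-F$. Here $P$ is the total pressure on the plane $\{x\cdot e=s\}$ and $F$ is the attraction between its two sides.

If $U$ touches a barrier from below, then the slabs around the contact plane contain little mass. The contact condition thus selects a plane that avoids the dense clumps. A scaling argument turns the mass bound into a bound on $P$. In the tail this bound is superlinear in the mass, whereas the attraction of the bulk is linear. This gives Theorem \ref{thm:tail}.

For a plane through the bulk the two bounds have the same order, and we need to gain a small factor. We show that matter near equilibrium cannot transmit an appreciable compressive force across a contact plane. It would have to form a long column, and the attraction along such a column diverges. Since the total energy dissipation is finite, this gives Theorem \ref{thm:bulk}.

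\subsubsection{Convergence to equilibrium}
Let $\rho_M$ be the radial steady state of mass $M$ centered at the origin. It is given by the Lane--Emden equation of index $1/(m-1)$, and its support is a ball $\overline B_{r_M}$.

\begin{theorem}\label{thm:main}
Let $m>3/2$, and let $\rho_0\ge0$ be continuous and compactly supported, with mass $M>0$ and center of mass $0$. Then $\sup_{T>0}\cR(T)<\infty$ and
\[
\lim_{t\to\infty}\|\rho(t)-\rho_M\|_{L^\infty(\R^3)}=0.
\]
Moreover, $\supp\rho(t)$ converges to $\overline B_{r_M}$ in the Hausdorff distance.
\end{theorem}

The theorem does not cover $4/3<m\le3/2$ or dimensions four and higher, and it gives no rate of convergence.

\subsection{Organization}
Section \ref{sec:history} compares these results with earlier work, and Section \ref{sec:prelim} records the facts we quote. In Section \ref{sec:barrier} we deduce Theorem \ref{thm:tail} from an inequality at a contact plane. Section \ref{sec:contributions} reduces that inequality to a pointwise estimate, which is proved in Section \ref{sec:pointwise}. Theorem \ref{thm:bulk} is proved in Section \ref{sec:bulk} and Theorem \ref{thm:main} in Section \ref{sec:final}.

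\subsection{Notation and terminology}
We write $\br{x}=(1+|x|^2)^{1/2}$, $x_e=x\cdot e$, and $\mu_t(E)=\int_E\rho(t,x)\dd x$. We omit $t$ when it is fixed. In double integrals, $\rho\rho$ stands for $\rho(x)\rho(y)\dd x\dd y$. Given $e$ and $s$, we use the plane and the slabs
\[
H=\{x_e=s\},\qquad S_a=\{|x_e-s|\le a\}.
\]
We fix the exponents
\begin{equation}\label{eq:exponents}
n=\frac1{m-1}\in(0,2),\qquad \beta=2-\frac n2,\qquad\text{so that}\qquad 1<\beta<\min\{2,3-n\}.
\end{equation}
Positive constants $c,C$ may depend on $m$ and $\rho_0$, but never on time. In Sections \ref{sec:pointwise} and \ref{ss:force} they do not depend on $\rho_0$.

\section{Relationship to known results on long time behavior}\label{sec:history}

\subsection{Radial solutions and lower dimensions}
For radial solutions, the mass in a ball solves a local equation with a comparison principle. Kim and Yao \cite{KY} used it to prove confinement and exponential convergence for all $m>4/3$. For nonradial data their comparison bounds the concentration of the solution from above, which does not limit spreading.

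In two dimensions, the attraction contributes a constant to the derivative of the second moment. This is used in \cite{CHVY} to bound that moment. In three dimensions the identity reads
\[
\frac{\rm d}{{\rm d}t}\int|x|^2\rho=6\int\rho^m-\int\rho v,
\]
and both terms depend on the shape of every clump. Shu \cite{Shu1,Shu2} proved tightness for classes of weakly attractive potentials, in one dimension and for radial solutions in two dimensions. To our knowledge, neither tightness nor convergence was known for general nonradial solutions of \eqref{eq:KS}, for any $m>4/3$.

\subsection{The origin of the method}
The barrier scheme of Sections \ref{sec:barrier} and \ref{sec:contributions} comes from \cite{GHS}. Related arguments have since given global solutions of the Landau--Fermi--Dirac equation \cite{GH} and of the hard sphere Boltzmann equation in one space dimension \cite{Zhu}. In \cite{GHS} the bulk term is discarded once its sign is known. We keep it, and this makes our bounds uniform in time.

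We also borrow three classical devices. Weighted masses are used to control porous medium flows with quadratically growing pressure in \cite{BCP}. The sup-convolution in Section \ref{sec:bulk} is standard for fully nonlinear equations \cite{CC}. Assigning the force between two points to the segment that joins them goes back to Irving and Kirkwood \cite{IK}.

\subsection{The restrictions on the exponent and the dimension}
The condition $m>3/2$ has two roles. It allows the choice of $\beta$ in \eqref{eq:exponents}. It also makes $R^n$ small compared with $R^2$, which we use to handle both the initial times and the energy dissipation.

The dimension enters through scaling. In $\R^3$, mass divided by length scales like $\rho^{m-1}$, and this ratio is exactly what a contact plane controls.

\section{Preliminaries}\label{sec:prelim}

\subsection{Known well-posedness, regularity, and symmetry}\label{ss:known}
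We quote three results. The first collects standard facts from \cite{BRB,BL,KY}.

\begin{theorem}\label{thm:known}
Let $m>4/3$, and let $\rho_0\geq0$ be continuous and compactly supported. Then \eqref{eq:KS} has a unique global nonnegative weak solution
\[
\rho\in C([0,\infty);L^1(\R^3))\cap L^\infty((0,\infty)\times\R^3),\qquad \nabla\rho^m\in L^2_{\rm loc}([0,\infty);L^2(\R^3)).
\]
Its mass is conserved, and its support is bounded on bounded time intervals. Set
\[
J=\rho\nabla v-\nabla\rho^m,\qquad \cD(t)=\int_{\{\rho>0\}}\frac{|J|^2}{\rho}\dd x,\qquad
\mathcal E(\rho)=\int\Big(\frac{\rho^m}{m-1}-\frac{\rho v}2\Big)\dd x.
\]
Then $\mathcal E(\rho(t))+\int_0^t\cD\le\mathcal E(\rho_0)$ for almost every $t$.
\end{theorem}

By a solution we always mean one of these. We will often use the elementary inequality
\begin{equation}\label{eq:interp}
\int\frac{g(y)}{|x-y|^k}\dd y\le C\|g\|_{L^\infty}^{k/3}\|g\|_{L^1}^{1-k/3},\qquad g\geq0,\quad k=1,2.
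\end{equation}
It shows that $v$ and $\nabla v$ are bounded uniformly in time. Hence $\mathcal E$ is bounded below, and
\begin{equation}\label{eq:diss}
\int_0^\infty\cD(t)\dd t<\infty,\qquad \int|J|\dd x\le (M\cD)^{1/2}.
\end{equation}

The second result is the interior H\"older estimate for the porous medium equation with a drift \cite{KZ,HZ}.

\begin{theorem}\label{thm:holder}
Let $g$ be a weak solution of $\partial_tg=\Delta g^m-\nabla\cdot(gb)$ in $(-1,0]\times B_1$, with $0\le g\le A$ and $|b|\le A$. Then $\|g\|_{C^\alpha((-1/4,0]\times B_{1/2})}\le C$, where $\alpha\in(0,1)$ and $C$ depend only on $m$ and $A$.
\end{theorem}

In particular, $\rho$ is continuous for $t>0$ and uniformly H\"older continuous on $[1,\infty)\times\R^3$. For $t\geq1$, we thus have $\rho(t,\cdot)\geq\rho(t,x)/2$ within distance $c\rho(t,x)^{1/\alpha}$ of $x$. It follows that for every plane $H$,
\begin{equation}\label{eq:slice}
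\sup_H\rho(t)^{m-1}\le C\Big(\int_H\rho(t)\Big)^{\vartheta}\quad\text{for }t\geq1,\qquad \vartheta=\frac{\alpha(m-1)}{2+\alpha}.
\end{equation}

The third result is a special case of the symmetry theorem of \cite{CHVY}.

\begin{theorem}\label{thm:sym}
Let $g\geq0$ be bounded and compactly supported, and suppose that $\nabla g^m=g\nabla\big(\frac1{4\pi|x|}*g\big)$ in distributions. Then $g$ is radially nonincreasing about some point.
\end{theorem}

\subsection{Rewriting the equation}
For smooth $\phi$, symmetrizing the nonlocal term gives
\begin{equation}\label{eq:weak}
\frac{\rm d}{{\rm d}t}\int\phi\rho=\int J\cdot\nabla\phi
=\int\rho^m\Delta\phi-\frac1{8\pi}\iint\big(\nabla\phi(x)-\nabla\phi(y)\big)\cdot\frac{x-y}{|x-y|^3}\,\rho\rho .
\end{equation}
Thus the center of mass is conserved. The double integral is nonnegative when $\phi$ is convex. Since $\rho$ is bounded, induction on the integer $k$ gives
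\begin{equation}\label{eq:moments}
\int|x|^{2k}\rho(t)\le C_k(1+t)^k.
\end{equation}

For $t>0$, the function $U$ in \eqref{eq:U} is $C^2$ in $s$, with
\begin{equation}\label{eq:Us}
\partial_sU=-\mu(\{x_e>s\}),\qquad \partial_s^2U=\int_H\rho.
\end{equation}
Its second differences control the mass of slabs:
\begin{equation}\label{eq:second}
U(s+2a)+U(s-2a)-2U(s)=\int(2a-|x_e-s|)_+\,\rho\geq a\,\mu(S_a).
\end{equation}
Applying \eqref{eq:weak} to mollifications of $(x_e-s)_+$, we find that $U$ is $C^1$ in $t>0$, with
\begin{equation}\label{eq:Ut}
\partial_tU=P-F,\qquad P=\int_H\rho^m,\qquad F=\frac1{4\pi}\iint_{x_e>s>y_e}\frac{x_e-y_e}{|x-y|^3}\,\rho\rho.
\end{equation}
The integrand in $F$ is nonnegative. We write $F_a$ for the part of $F$ in which $x,y\in S_a$.

\subsection{Scaling}
For $\lambda>0$, let $\ell_\lambda=\lambda^{(1-n)/2}$. If $\rho$ is a solution, so is
\begin{equation}\label{eq:scaling}
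\lambda^{-n}\rho(\lambda^{-n}t,\ x_0+\ell_\lambda x).
\end{equation}
This transformation divides $\rho^{m-1}$ and $t^{1-m}$ by $\lambda$, lengths by $\ell_\lambda$, and masses by $\lambda\ell_\lambda=\lambda^{(3-n)/2}$. It divides each of $P$, $F$, and $\int|J|\dd x$ by $\lambda^2$.

\section{Propagation of bounds on the support}\label{sec:barrier}

Our barrier is
\begin{equation}\label{eq:barrier}
\bb(s)=\eps R\,(1-s/R)_+^q,
\end{equation}
with $q$ large and $\eps$ small. The next lemma contains the property we need.

\begin{lemma}\label{lem:contact}
There are an integer $q\geq3$ and constants $\eps,R_0>0$, depending only on $m$ and $\rho_0$, with the following property. Let $R\geq R_0$ and $t\geq1$, and suppose that
\[
\supp\rho(t)\subset\overline B_{2R},\qquad \mu_t(B_{R/4})\geq M/2.
\]
If $U(t,e,\cdot)-\bb$ attains a positive maximum over $[0,\infty)$ at a point $s>R/2$, then $\partial_tU(t,e,s)<0$.
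\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:tail}]
Let $L=\sup_{t\le T}\int|x|\rho(t)$ and $R=\cR(T)/2$. Suppose, for a contradiction, that
\[
R>\max\{R_0,\ 2\cR(1),\ 8L/M,\ 2^qL/\eps\}.
\]
Then $\mu_t(B_{R/4})\geq M/2$ for $t\le T$. Fix $\tau>0$. We claim that
\begin{equation}\label{eq:claim}
U<\bb+\tau\qquad\text{on }[0,T]\times\mathbb S^2\times[0,\infty).
\end{equation}

For $0\le s\le R/2$ we have $U\le L<\bb$. Also $U=0$ if $s\geq2R$, or if $s\geq R/2$ and $t\le1$. If \eqref{eq:claim} fails, compactness therefore gives a first time $t$ at which $U(t,e,s)=\bb(s)+\tau$ for some $e$ and $s$. Necessarily $t>1$ and $s>R/2$. At this point $\partial_tU\geq0$, contrary to Lemma \ref{lem:contact}.

Letting $\tau\to0$ in \eqref{eq:claim} gives $U(t,e,R)=0$ for all $t\le T$ and all $e$. Hence $\cR(T)\le R$, which contradicts the definition of $R$.
\end{proof}

\section{Local and nonlocal contributions at a contact plane}\label{sec:contributions}

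We bound $F$ from below using only the bulk, and we bound $P$ from above using the mass near the plane.

\subsection{The nonlocal contribution of the bulk}

\begin{lemma}\label{lem:attraction}
Suppose that $\supp\rho(t)\subset\overline B_{R}$ and $\mu_t(B_r)\geq M/2$. Then for $s>r$,
\[
F\geq\frac{M(s-r)}{64\pi R^3}\,|\partial_sU|.
\]
\end{lemma}

\begin{proof}
Keep only the pairs with $y\in B_r$ in \eqref{eq:Ut}. For these, $x_e-y_e\geq s-r$ and $|x-y|\le2R$.
\end{proof}

\subsection{The local contribution of the pressure}
We measure the mass near a point by
\begin{equation}\label{eq:W}
W_\lambda(t,x)=\frac1{\lambda\ell_\lambda}\int\br{\frac{y-x}{\ell_\lambda}}^{-\beta}\rho(t,y)\dd y
=\frac1{\lambda\ell_\lambda}\int_0^\infty\mu_t\big(B_{r\ell_\lambda}(x)\big)\,k(r)\dd r.
\end{equation}
Here $k(r)=\beta r\br r^{-\beta-2}$ is a probability density. Its first moment is finite because $\beta>1$.

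The next lemma bounds the density by the mass \emph{at the same time}. This matters because a contact plane carries information about one instant only.

\begin{lemma}\label{lem:pointwise}
There is $\Gamma$, depending only on $m$, such that for every solution, every $t>0$, and every $x\in\R^3$,
\[
\lambda\geq t^{1-m}\quad\text{and}\quad W_\lambda(t,x)\le1\qquad\Longrightarrow\qquad\rho(t,x)^{m-1}\le\Gamma\lambda.
\]
\end{lemma}

\begin{corollary}\label{cor:pointwise}
There is $\gamma>1$, depending only on $m$, such that for all $t,h>0$ and $x\in\R^3$,
\[
\rho(t,x)^{m-1}\le C\Big(\sup_{0<a\le h}\frac{\mu_t(B_a(x))}a+h^{-\gamma}+t^{1-m}\Big).
\]
\end{corollary}

\begin{proof}
Call the supremum $\Theta$. Splitting the last integral in \eqref{eq:W} at $r=h/\ell_\lambda$ gives
\[
W_\lambda\le C\Theta\lambda^{-1}+Mh^{-\beta}\lambda^{-\beta'},\qquad \beta'=1+\tfrac12(n-1)(\beta-1)\in(0,\beta).
\]
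Set $\gamma=\beta/\beta'$ and apply Lemma \ref{lem:pointwise} with $\lambda$ a large multiple of $\Theta+h^{-\gamma}+t^{1-m}$.
\end{proof}

\subsection{The reduction of Lemma \ref{lem:contact}}

\begin{proof}[Proof of Lemma \ref{lem:contact}]
Since $\gamma>1$ and $m>3/2$, we can fix $\delta\in(0,1)$ with
\begin{equation}\label{eq:delta}
(1-\delta)\gamma>1+\delta,\qquad(2-\delta)(m-1)>1+\delta.
\end{equation}
Next fix an integer $q\geq3$ with $(q-2)\vartheta\geq1+2/\delta$, where $\vartheta$ is from \eqref{eq:slice}. We will choose $\eps$ and then $R_0$.

At the maximum, \eqref{eq:Us} gives
\[
\mu(\{x_e>s\})=|\bb'(s)|,\qquad\int_H\rho\le\bb''(s).
\]
The first quantity is positive because $U>0$. Hence $\zeta=1-s/R$ lies in $(0,1/2)$, and
\[
\bb''(s)=\frac{(q-1)|\bb'(s)|}{\zeta R}\le\frac{\eps q^2\zeta^{q-2}}R.
\]
Lemma \ref{lem:attraction} gives $F\geq c_1R^{-2}|\bb'(s)|$, with $c_1$ depending only on $M$. Since $P\le\bb''(s)\sup_H\rho^{m-1}$, we obtain $P<F$ once we show that
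\begin{equation}\label{eq:goal}
\sup_H\rho^{m-1}\le\frac{c_1\zeta}{qR}.
\end{equation}

\smallskip
\noindent\textbf{Case 1: $\zeta\le R^{-\delta}$.}
By \eqref{eq:slice} and the choice of $q$, we have $\sup_H\rho^{m-1}\le C\zeta^{(q-2)\vartheta}\le C\zeta R^{-2}$. This gives \eqref{eq:goal} for large $R$.

\smallskip
\noindent\textbf{Case 2: $\zeta>R^{-\delta}$.}
First, $t$ must be large. Indeed, \eqref{eq:moments} with $k=q+1$ gives
\[
\eps R^{1-q\delta}\le\bb(s)\le U\le s^{1-2k}\int|x|^{2k}\rho\le CR\,(t/R^2)^{q+1}.
\]
Thus $t\geq R^{2-\delta}$ when $R$ is large, depending on $\eps$.

Next let $0<a\le\zeta R/2$, so that $s-2a\geq0$. Since $s$ is a maximum of $U-\bb$, the second difference of $U$ is at most that of $\bb$. By \eqref{eq:second},
\[
\frac{\mu(S_a)}a\le4\bb''(s-\zeta R)=2^q\bb''(s)\le\frac{2^qq^2\eps\zeta}R.
\]
For $x\in H$ we have $B_a(x)\subset S_a$. Corollary \ref{cor:pointwise} with $h=\zeta R/2$ therefore yields
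\[
\sup_H\rho^{m-1}\le C\Big(\frac{2^qq^2\eps\zeta}R+R^{-(1-\delta)\gamma}+R^{-(2-\delta)(m-1)}\Big).
\]
Choose $\eps$ so that the first term contributes at most half of the right side of \eqref{eq:goal}. By \eqref{eq:delta}, the other two terms are $o(R^{-1-\delta})$, while $\zeta/R>R^{-1-\delta}$. Hence \eqref{eq:goal} holds for large $R$.
\end{proof}

\section{A pointwise estimate for the density}\label{sec:pointwise}

In this section, constants depend only on $m$. We show that the best constant in Lemma \ref{lem:pointwise} cannot be large.

\begin{proof}[Proof of Lemma \ref{lem:pointwise}]
Let $\lambda_*(t,x)$ be the smallest $\lambda\geq t^{1-m}$ with $W_\lambda(t,x)\le1$. It exists because $W_\lambda$ is continuous in $\lambda$ and tends to zero as $\lambda\to\infty$. Fix $T>0$ and set
\[
G=\sup_{(0,T]\times\R^3}\frac{\rho^{m-1}}{\lambda_*}\le\big(T\|\rho\|_{L^\infty}\big)^{m-1}<\infty.
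\]
We must bound $G$ in terms of $m$, so we may assume that $G$ is large.

Choose a point where the quotient is at least $G/2$. The quotient is invariant under \eqref{eq:scaling}. We may therefore assume that the point is $(t_0,0)$ and that $\lambda_*(t_0,0)=1$. With $\psi=\br x^{-\beta}$ and $Y(t)=\int\psi\rho(t)$, we then have
\[
t_0\geq1,\qquad Y(t_0)\le1,\qquad\rho(t_0,0)^{m-1}\geq G/2.
\]

\smallskip
\noindent\textbf{Step 1: quadratic growth.}
Let $t\in[t_0-1/2,t_0]$ be a time with $Y(t)\le2$. Given $x$, put $\lambda=A\br x^2$ with $A\geq2^{m-1}$. Then $\lambda\geq t^{1-m}$. Both $\br x$ and $\ell_\lambda$ are at most $\lambda^{1/2}$, so
\[
\br y\le\br x+|y-x|\le(2\lambda)^{1/2}\br{\frac{y-x}{\ell_\lambda}}.
\]
Consequently $W_\lambda(t,x)\le2(2\lambda)^{\beta/2}\lambda^{-(3-n)/2}$. Since $\beta<3-n$, this is at most $1$ if $A=A(m)$ is large. By the definition of $G$,
\begin{equation}\label{eq:growth}
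\rho(t,x)^{m-1}\le AG\br x^2\qquad\text{for all }x.
\end{equation}

\smallskip
\noindent\textbf{Step 2: the weighted mass at earlier times.}
At such a time we estimate $Y'$ from \eqref{eq:weak}. Since $|\Delta\psi|\le C\br x^{-2}\psi$, the diffusion term is bounded by $CG$. In the double integral we may assume by symmetry that $|x|\le|y|$. Then
\[
|\nabla\psi(x)-\nabla\psi(y)|\le C\psi(x)\min\big\{|x-y|\br x^{-2},\,1\big\}.
\]
So the double integral is bounded in absolute value by
\[
C\int\psi(x)\rho(x)\bigg(\br x^{-2}\int_{|y|\le2\br x}\frac{\rho(y)}{|x-y|}\dd y+\int_{|y|>2\br x}\frac{\rho(y)}{|x-y|^2}\dd y\bigg)\dd x.
\]
The ball $\{|y|\le2\br x\}$ has mass at most $C\br x^\beta$. By \eqref{eq:interp} and \eqref{eq:growth}, the first inner integral is at most
\[
CG^{n/3}\br x^{2(n+\beta)/3}\le CG\br x^2.
\]
The second is at most $CY$, because $\beta<2$. Thus $|Y'|\le CG$ as long as $Y\le2$. By continuity, $Y\le2$ and \eqref{eq:growth} hold on the whole interval $[t_0-c/G,t_0]$.

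\smallskip
\noindent\textbf{Step 3: conclusion by scaling.}
On $[t_0-c/G,t_0]\times B_1$ we now have $\rho\le CG^n$. We also have $|\nabla v|\le CG^{2n/3}$ there, by \eqref{eq:interp} for the mass in $B_2$ and by $Y\le2$ for the rest. Let $a=G^{-n/6}$ and
\[
g(t,x)=G^{-n}\rho(t_0+a^2t/G,\ ax).
\]
For large $G$, this function is bounded by $C$ on $(-1,0]\times B_1$. It solves the equation of Theorem \ref{thm:holder} with
\[
|b|=a|\nabla v|/G\le CG^{n/2-1}\le C.
\]
Since $g(0,0)\geq2^{-n}$, that theorem gives $\int_{B_1}g(0,x)\dd x\geq c$. Therefore
\[
cG^{n/2}=cG^na^3\le\mu_{t_0}(B_a)\le CY(t_0)\le C.
\]
This bounds $G$ and proves the lemma.
\end{proof}

\section{A priori estimates for the bulk}\label{sec:bulk}

\subsection{The reduction of Theorem \ref{thm:bulk}}
Suppose that the slabs around $H$ satisfy $\mu(S_a)\le\theta a$. At late times, Lemma \ref{lem:pointwise} then gives $P\le C\theta^2$. The next lemma says that the attraction between points near $H$ cancels almost all of this pressure, unless the flux is appreciable.

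\begin{lemma}\label{lem:force}
For every $\eta>0$ there is $K\geq1$, depending only on $\eta$ and $m$, with the following property. Let $\rho$ be a solution, let $\theta>0$, and let $t\geq K\theta^{-n}$ be a time at which $\nabla\rho^m\in L^2(\R^3)$. If $\mu_t(S_a)\le\theta a$ for all $a>0$, then
\[
P-F_{K\ell_\theta}\le\eta\theta^2+K\int_{S_{K\ell_\theta}}|J|\dd x.
\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:bulk}]
Fix $\Lambda\geq1$, and let $K$ be given by Lemma \ref{lem:force} with $\eta=\Lambda^{-3}$. Set $R=\cR(T)$, $\theta=\Lambda/R$, and $\ell=\ell_\theta$, so that $\ell^2R=\Lambda^{1-n}R^n$. We may assume that $R\geq1$ and $K\ell\le R/\Lambda$. Otherwise $R\le C_\Lambda$ and there is nothing to prove.

Fix a direction $e$. We touch $U$ from above by parabolas, setting
\[
\Psi(t,b)=\max_{s\in\R}\Big(U(t,e,s)-\frac\theta8(s-b)^2\Big),\qquad\Phi(t)=\int_0^R\Psi(t,b)\dd b.
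\]
Since $-M\le\partial_sU\le0$, we have $0\le\Psi(t,b)-U(t,e,b)\le2M^2/\theta$. Hence, for $t\le T$,
\begin{equation}\label{eq:Phi}
0\le\Phi(t)-\frac12\int(x_e)_+^2\,\rho(t)\le\frac{2M^2R^2}\Lambda.
\end{equation}

\smallskip
\noindent\textbf{Step 1: the contact planes.}
Let $s=s(t,b)$ be the largest maximizer. By \eqref{eq:second}, the corresponding slabs satisfy $\mu(S_a)\le\theta a$ for every $a>0$. The first order condition is
\[
s-b=\frac4\theta\,\partial_sU(t,e,s)\in[-4M/\theta,0].
\]
Comparing the maximization problems for $b<b'$ shows that $s(t,b)\le s(t,b')$. Since $U$ is convex in $s$, the first order condition then gives
\begin{equation}\label{eq:expand}
s(t,b')-s(t,b)\geq b'-b.
\end{equation}
Finally, $\Psi$ is Lipschitz in $t$, uniformly in $b$. Wherever $\partial_t\Psi$ exists, it equals $\partial_tU(t,e,s(t,b))$.

\smallskip
\noindent\textbf{Step 2: the long range attraction.}
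Let $b\geq0$. By antisymmetry, and because the center of mass is zero,
\[
\iint_{x_e>s>y_e}(x_e-y_e)\,\rho\rho=M\int_{x_e>s}x_e\,\rho=M\big(U(t,e,s)+s\,\mu(\{x_e>s\})\big)\geq M\Big(\Psi-\frac{4M^2}\theta\Big).
\]
Pairs in $S_{K\ell}$ contribute at most $2K\ell M^2$ to the left side. All pairs satisfy $|x-y|\le2R$. Therefore
\[
F-F_{K\ell}\geq cR^{-3}\Psi-C\Lambda^{-1}R^{-2}.
\]

\smallskip
\noindent\textbf{Step 3: a differential inequality.}
Let $t_1=K\theta^{-n}\le C_\Lambda R^n$, and note that $\eta\theta^2=\Lambda^{-1}R^{-2}$. For almost every $(t,b)\in[t_1,T]\times[0,R]$, Lemma \ref{lem:force} and Step 2 give
\[
\partial_t\Psi\le-cR^{-3}\Psi+C\Lambda^{-1}R^{-2}+K\int_{|x_e-s(t,b)|\le K\ell}|J|\dd x.
\]
By \eqref{eq:expand}, each point $x$ lies in this slab for a set of $b$ of measure at most $2K\ell$. Integrating in $b$ and using \eqref{eq:diss}, we obtain
\[
\Phi'+cR^{-3}\Phi\le\frac C{\Lambda R}+2K^2\ell(M\cD)^{1/2}\le\frac{C}{\Lambda R}+C_\Lambda R^n\cD.
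\]
Since $\cD$ is integrable, $\Phi(t)\le\Phi(t_1)+CR^2/\Lambda+C_\Lambda R^n$ on $[t_1,T]$.

For $t\le t_1$, the second moment is at most $C_\Lambda R^n$ by \eqref{eq:moments}. We now use \eqref{eq:Phi} and sum over the six directions $\pm e_i$. This gives
\[
\sup_{t\le T}\int|x|^2\rho(t)\le\frac{CR^2}\Lambda+C_\Lambda R^n,
\]
with $C$ independent of $\Lambda$. Since $n<2$, the theorem follows by taking $\Lambda$ large.
\end{proof}

\subsection{The net force across a contact plane}\label{ss:force}

\begin{proof}[Proof of Lemma \ref{lem:force}]
By scaling and a rigid motion, we may take $\theta=1$ and $H=\{x_1=0\}$. We write $x=(x_1,x')$, and $D_w(z)$ denotes the disc in $H$ of radius $w$ and center $z$. Constants called $C$ depend only on $m$.

Suppose that the lemma fails for some $\eta\in(0,1)$. For each integer $j\geq1$ there are then a solution and a time $t\geq j$ with
\begin{equation}\label{eq:contra}
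\mu(S_a)\le a\quad\text{for all }a>0,\qquad P-F_j>\eta+j\int_{S_j}|J|.
\end{equation}
We suppress the dependence of the solution on $j$. We will find mass on both sides of $H$ at every large scale, and conclude that $F_j$ is unbounded.

\smallskip
\noindent\textbf{Step 1: the density is bounded off a small set.}
Let $\Theta(x)=\sup_{a\geq1}\mu(B_a(x))/a$ and $Z=\{\Theta>1000\}$. If $x$ is within distance $1$ of a point outside $Z$, then $\mu(B_a(x))\le1000(1+a)$ for all $a>0$. By \eqref{eq:W},
\[
W_\lambda(x)\le\frac{C(1+\ell_\lambda)}{\lambda\ell_\lambda},
\]
which is at most $1$ for some large $\lambda=\lambda(m)$. Lemma \ref{lem:pointwise} gives
\begin{equation}\label{eq:offZ}
\rho\le C\qquad\text{within distance $1$ of any point outside }Z.
\end{equation}
On $H$ we have $\Theta\le1$ and $\int_H\rho\le1/2$. Hence $P\le C$, and \eqref{eq:contra} implies
\begin{equation}\label{eq:Fbound}
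F_j\le C,\qquad\int_{S_j}|J|\le C/j.
\end{equation}

Each $x\in Z\cap S_h$ is the center of a ball of radius $a\geq1$ with $1000a<\mu(B_a(x))\le h+a$. These balls lie in $S_{2h}$, which has mass at most $2h$. By the Vitali covering lemma,
\begin{equation}\label{eq:cover}
Z\cap S_h\text{ is covered by finitely many balls whose diameters sum to at most }h/50.
\end{equation}

\smallskip
\noindent\textbf{Step 2: localizing the excess pressure.}
For $E\subset H$, let $P(E)=\int_E\rho^m$. Let $F_j(E)$ be the part of $F_j$ coming from pairs whose segment crosses $H$ in $E$. Both are nonnegative measures on $H$.

The set $\{\rho^{m-1}\le\eta\}$ contributes at most $\eta/2$ to $P$. Let $\lambda=\eta/\Gamma$, and take $j$ so large that $\lambda\geq j^{1-m}$. If $z\in H$ and $\rho(z)^{m-1}>\eta$, then $W_\lambda(z)>1$ by Lemma \ref{lem:pointwise}. Since $\mu(B_a(z))\le a$, formula \eqref{eq:W} gives, for every $r_0>0$,
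\[
\lambda\ell_\lambda<\mu(B_{r_0}(z))+\ell_\lambda\int_{r_0/\ell_\lambda}^\infty rk(r)\dd r.
\]
Thus $\mu(B_{r_0}(z))\geq\lambda\ell_\lambda/2$ for some $r_0=r_0(\eta,m)$. The slab $S_{r_0}$ has mass at most $r_0$. So all such points $z$ are covered by at most $N_0=N_0(\eta,m)$ discs of radius $2r_0$.

Along a subsequence, the distance between any two of the centers either stays bounded or tends to infinity. Group the centers accordingly, and choose one representative $z$ from each group. There are a fixed $w_0$ and a sequence $w_j\to\infty$ such that the discs $D_{w_0}(z)$ cover $H\cap\{\rho^{m-1}>\eta\}$, while the discs $D_{w_j}(z)$ are disjoint. By \eqref{eq:contra},
\[
\sum_z\big(P(D_{w_0}(z))-F_j(D_{w_j}(z))\big)\geq\eta/2.
\]
After a translation parallel to $H$, we may therefore assume that
\begin{equation}\label{eq:excess}
P(D_{w_0})-F_j(D_{w_j})\geq\sigma:=\frac\eta{2N_0},
\end{equation}
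with both discs centered at the origin.

\smallskip
\noindent\textbf{Step 3: a test function that avoids the dense set.}
Let $\eps\in(0,1)$, to be chosen in terms of $\sigma$. For large $r$, set
\[
\kappa=\eps(\log r)^{-1/3},\qquad w=r/\kappa,\qquad h=4r/\eps.
\]
We take $r$ so large, independently of $j$, that $h\le w\le r^2$ and $w\geq3w_0$. With $r$ fixed, we take $j$ so large that $h\le j$ and $3w\le w_j$.

For $i=2,3$, we choose $b_i\in[-w/4,w/4]$ such that the plane $V_i=\{x_i=b_i\}$ misses $Z\cap S_h$ and
\begin{equation}\label{eq:vertical}
\mu\big(S_h\cap\{|x_i-b_i|\le a\}\big)\le Cha/w\qquad\text{for all }a>0.
\end{equation}
By \eqref{eq:cover}, the first condition excludes a set of $b_i$ of measure at most $w/50$. Since $\mu(S_h)\le h$, the weak type maximal inequality on the line shows that the second excludes measure at most $w/4$, if $C$ is large. So the choice is possible.

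The attraction across $V_i$ satisfies
\begin{equation}\label{eq:tension}
T_i:=\iint_{\substack{x,y\in S_h\\ x_i>b_i>y_i}}\frac{\rho\rho}{|x-y|^2}\le C+C\Big(\frac hw\Big)^2\log w.
\end{equation}
Indeed, the pairs with $x_i-y_i\le1$ contribute at most $C$, by \eqref{eq:interp}, \eqref{eq:offZ}, and \eqref{eq:vertical}. Those with $2^l<x_i-y_i\le2^{l+1}$ contribute at most $C\min\{h/w,\,2^{-l}h\}^2$, and we sum over $l\geq0$. Since $h/w=4(\log r)^{-1/3}$, our choice of $\kappa$ gives
\begin{equation}\label{eq:kT}
\kappa T_i\le C\eps.
\end{equation}

Now define the convex, piecewise affine function
\[
N(x)=\max\{x_1,-\eps x_1\}+\kappa|x_2-b_2|+\kappa|x_3-b_3|.
\]
We have $|\nabla N|^2\le3$ for $x_1>0$, and $|\nabla N|^2\le3\eps^2$ for $x_1<0$. Moreover,
\[
D_{w_0}\subset\{N\le r\},\qquad\{N\le2r\}\subset\{-2r/\eps\le x_1\le2r,\ |x'|<3w\}\subset S_{h/2}.
\]
Apply \eqref{eq:cover} to $S_{2r}$ above $H$ and to $S_{2r/\eps}$ below $H$. It shows that $N(Z)\cap[r,2r]$ is covered by finitely many intervals of total length at most $4\sqrt3\,r/50<r/4$. Hence there is a smooth probability density $\omega\le2/r$, supported in $[r,2r]$, that vanishes on $N(Z)$. Set
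\[
\phi=f(N),\qquad f(\xi)=\int(a-\xi)_+\,\omega(a)\dd a.
\]
Then $f''=\omega$ and $-1\le f'\le0$. Also $f'=-1$ on $(-\infty,r]$ and $f=0$ on $[2r,\infty)$.

\smallskip
\noindent\textbf{Step 4: the balance of forces.}
The function $\phi$ is Lipschitz, and $\Delta\phi$ is the finite measure
\[
\Delta\phi=\omega(N)|\nabla N|^2+f'(N)\big((1+\eps)\delta_H+2\kappa\delta_{V_2}+2\kappa\delta_{V_3}\big).
\]
Since $\rho^m$ is continuous and belongs to $H^1$, we have
\begin{equation}\label{eq:balance}
\int J\cdot\nabla\phi=\int\rho^m\Delta\phi+\int\rho\nabla v\cdot\nabla\phi.
\end{equation}
By \eqref{eq:Fbound}, the left side is at least $-C/j$.

For the pressure term, let $\mathcal C_r^\pm=\{0<\pm x_1\le2r,\ |x'|<3w\}$. By \eqref{eq:offZ}, we have $\rho\le C$ wherever $\omega(N)>0$. The mass of $\{N\le2r\}$ below $H$ is at most $2r/\eps$. Dropping the nonpositive terms on $V_2$ and $V_3$, we get
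\begin{equation}\label{eq:pressure}
\int\rho^m\Delta\phi\le\frac Cr\,\mu(\mathcal C_r^+)+C\eps-(1+\eps)P(D_{w_0}).
\end{equation}

For the attraction term, we split the mass that generates $v$. On $S_{h/2}$, the mass outside $S_h$ produces a field of size at most
\[
C\int_{|y_1|>h}y_1^{-2}\rho(y)\dd y\le C/h.
\]
Since $\int\rho|\nabla\phi|\le Cr$, its contribution to \eqref{eq:balance} is at most $C\eps$.

We symmetrize the contribution of the mass inside $S_h$, as in \eqref{eq:weak}. Consider $\phi$ along the segment from $y$ to $x$. Its second derivative is nonnegative except where the segment crosses $H$, $V_2$, or $V_3$. Thus, for almost every pair,
\[
\big(\nabla\phi(x)-\nabla\phi(y)\big)\cdot(x-y)\geq-(1+\eps)|x_1-y_1|\,\mathbf 1_{[x,y]\cap D_{3w}\neq\emptyset}-2\kappa\sum_{i=2,3}|x_i-y_i|\,\mathbf 1_{[x,y]\cap V_i\neq\emptyset}.
\]
Together with \eqref{eq:kT}, this gives
\begin{equation}\label{eq:attr}
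\int\rho\nabla v\cdot\nabla\phi\le(1+\eps)F_j(D_{w_j})+C\eps.
\end{equation}
Combining \eqref{eq:excess} with \eqref{eq:balance}--\eqref{eq:attr}, we arrive at
\[
\sigma\le\frac Cr\,\mu(\mathcal C_r^+)+C\eps+\frac Cj.
\]

Fix $\eps$ with $C\eps\le\sigma/4$. The same argument applies after reflection in $H$. We conclude that there is $c_0\in(0,1)$, independent of $r$ and $j$, such that for every large $r$,
\begin{equation}\label{eq:column}
\mu(\mathcal C_r^\pm)\geq2c_0r\qquad\text{for all sufficiently large }j.
\end{equation}

\smallskip
\noindent\textbf{Step 5: the attraction diverges.}
The slab $S_{c_0r}$ has mass at most $c_0r$. By \eqref{eq:column}, each of the two sets $\mathcal C_r^\pm\setminus S_{c_0r}$ therefore has mass at least $c_0r$. If $x$ lies in the upper set and $y$ in the lower one, then $x_1-y_1\geq2c_0r$ and $|x-y|\le10w$. These pairs contribute at least
\[
\frac{c_0^3r^3}{Cw^3}=\frac{c_0^3\eps^3}{C\log r}
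\]
to $F_j$. For the radii $r_l=(4/c_0)^l$, the corresponding sets of pairs are disjoint, and $\sum_l1/\log r_l=\infty$. Taking enough of these radii, and then $j$ large, contradicts the bound $F_j\le C$ in \eqref{eq:Fbound}.
\end{proof}

\section{Deriving Theorem \ref{thm:main} from the a priori estimates}\label{sec:final}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We prove the three assertions in order.

\smallskip
\noindent\textbf{Step 1: confinement.}
Theorems \ref{thm:tail} and \ref{thm:bulk}, with the Cauchy--Schwarz inequality, give
\[
\cR(T)\le C+C\big(\eps\cR(T)^2+C_\eps\big)^{1/2}.
\]
Since $\cR(T)$ is finite, a small choice of $\eps$ gives $\cR(T)\le R$, with $R$ independent of $T$.

\smallskip
\noindent\textbf{Step 2: convergence of the density.}
The functions $\rho(t)$, $t\geq1$, are supported in $\overline B_R$, bounded, and equicontinuous. Let $g$ be the uniform limit of $\rho(t_k)$ along some sequence $t_k\to\infty$. It has mass $M$ and center of mass $0$.

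By \eqref{eq:diss}, there are times $t_k'$ with $t_k'-t_k\to0$ and $\|J(t_k')\|_{L^1}\to0$. By H\"older continuity in time, $\rho(t_k')\to g$ uniformly. Passing to the limit in the definition of $J$, we see that $g$ satisfies the hypothesis of Theorem \ref{thm:sym}. So $g$ is radially nonincreasing about a point, which must be the origin.

We recall why this determines $g$. On the ball $\{g>0\}$, the function $p=\frac m{m-1}g^{m-1}$ is a regular radial solution of
\[
-\Delta p=\Big(\frac{m-1}mp\Big)^n.
\]
Up to its first zero, it is determined by $p(0)$. By \eqref{eq:scaling}, its mass is a constant multiple of $p(0)^{(3-n)/2}$. Hence $g=\rho_M$. Every limit point is the same, so $\rho(t)\to\rho_M$ uniformly.

\smallskip
\noindent\textbf{Step 3: convergence of the support.}
By uniform convergence, each compact subset of $B_{r_M}$ eventually lies in $\supp\rho(t)$. Fix $s_1>s_0>r_M$. It remains to show that $\supp\rho(t)\subset\overline B_{s_1}$ for large $t$.

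By Step 2 and Lemma \ref{lem:attraction}, there is $\nu>0$ such that $F\geq2\nu|\partial_sU|$ for all $s\geq s_0$ and all large $t$. We use the retreating barrier
\[
\bb(t,s)=\eps\,(r(t)-s)_+^q,\qquad r(t)=\max\{s_1,\ R+s_1-\nu(t-t_1)\},
\]
with $q$ as in Lemma \ref{lem:contact}. Since $(q-2)\vartheta\geq1$, we can choose $\eps$ so small, independently of $t_1$, that
\begin{equation}\label{eq:retreat}
C(\partial_s^2\bb)^{1+\vartheta}<\nu|\partial_s\bb|\qquad\text{for }t\geq t_1\text{ and }s_0\le s<r(t),
\end{equation}
where $C$ is the constant in \eqref{eq:slice}. By Step 2, we can then choose $t_1\geq1$ so large that the bound on $F$ holds and $U(t,e,s_0)<\eps(s_1-s_0)^q$ for all $t\geq t_1$ and all $e$. Thus $U\le\bb$ when $s=s_0$ and $t\geq t_1$, and also when $t=t_1$ and $s\geq s_0$.

Suppose that $U-\bb$ reaches a value $\tau>0$ for the first time at some $t>t_1$ and $s>s_0$. There $\partial_sU=\partial_s\bb$, which is nonzero because $U>0$. Hence $s<r(t)$. Also $\int_H\rho\le\partial_s^2\bb$. By \eqref{eq:slice} and \eqref{eq:retreat},
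\[
\partial_tU=P-F<-\nu|\partial_s\bb|.
\]
The left time derivative of $\bb$ is at least $-\nu|\partial_s\bb|$, so this contradicts the choice of $t$.

Therefore $U\le\bb$ for all $t\geq t_1$ and $s\geq s_0$. For $t\geq t_1+R/\nu$, this gives $U(t,e,s_1)=0$ for every $e$. Hence $\supp\rho(t)\subset\overline B_{s_1}$.
\end{proof}

\end{document}
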